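\documentclass{amsart}
\usepackage{amssymb}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\cL{\mathcal L}
\newcommand\cC{\mathcal C}
\newcommand\cI{\mathcal I}
\newcommand\cT{\mathcal T}
\newcommand\cE{\mathcal E}
\newcommand\one{\mathbf 1}
\newcommand\eps{\varepsilon}
\newcommand\bcount{\operatorname{bc}}
\newcommand\scal[2]{\langle#1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\numberwithin{equation}{section}

\begin{document}
\title[Counting Paths in Quotients]{Counting Paths in Quotients of Acylindrically Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Bartholdi's formula, which refines Grigorchuk's, ties the series
  $F(t)$ counting the elements of a subgroup of a free group to the
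  series $G(t)$ counting the circuits in its Schreier graph. We show
  that, up to constants, such a relation holds in every acylindrically
  hyperbolic group, for every finite generating set. If there are $d$
  generators and the growth rate is $\omega$, then uniformly over all
  subgroups
  $$F(t)\asymp G(\omega t/d)\quad(0\le t\le1/\omega),\qquad 1-\alpha/\omega\asymp1-\nu,$$
  where $\alpha$ is the cogrowth and $\nu$ the spectral radius. For
  normal subgroups we also compare the coefficients. The proof goes
  through an exact renewal formula for the complete growth series. We
  deduce that these groups satisfy the Grigorchuk--Cohen amenability
  criterion and have purely exponential growth.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Pi$ be a group with a finite symmetric generating set $S$ of
cardinality $d$, and let $\omega$ be its exponential growth rate. A
subgroup $\Xi<\Pi$ can be counted in two ways. Write $f_n$ for the
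number of its elements of length $n$, and $g_n$ for the number of
words of length $n$ over $S$ whose value lies in $\Xi$; the latter are
the circuits at the base point of the Schreier graph
$\Xi\backslash\Pi$. Put
$$F(t)=\sum f_nt^n,\quad G(t)=\sum g_nt^n,\quad
\alpha=\limsup\sqrt[n]{f_n},\quad\nu=\frac1d\limsup\sqrt[n]{g_n}.$$
When the Cayley graph of $\Pi$ is a tree, $f_n$ counts the circuits
without backtracking and $\omega=d-1$. The main theorem of
Bartholdi~\cite{Bar} then gives
\begin{equation}\label{eq:bar}
  \frac{F(t)}{1-t^2}=\frac{G\left(\frac t{1+\omega t^2}\right)}{1+\omega t^2}.
\end{equation}
Comparing singularities yields Grigorchuk's formula~\cite{Gri,Coh},
which for $\alpha>\sqrt\omega$ reads
\begin{equation}\label{eq:gri}
  d(1-\nu)=(\omega-\alpha)(1-1/\alpha).
\end{equation}
In particular $\alpha=\omega$ exactly when the Schreier graph is
amenable.

Bartholdi asks what relation between $f_n$ and $g_n$ remains when
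$\Pi$ is not free. He obtains one, valid up to multiplicative
constants, for $PSL_2(\Z)$ and for some other virtually free groups
with adapted generators~\cite[\S8]{Bar}.

Later work has concentrated on the amenability criterion. Following
results of Brooks~\cite{Bro} and Stadlbauer~\cite{Sta} on Kleinian
groups, Coulon, Dal'Bo and Sambusetti~\cite{CDS} proved it for
hyperbolic groups. Coulon, Dougall, Schapira and Tapie~\cite{CDST}
extended it to strongly positively recurrent actions on proper
hyperbolic spaces; they also show that $\nu$ is close to $1$ when
$\alpha$ is close to $\omega$. Beyond hyperbolic spaces the results
are partial. Coulon~\cite{Cou} showed that $\alpha=\omega$ if $\Xi$ is
normal with amenable quotient and the metric has a strongly
contracting element. For arbitrary word metrics on acylindrically
hyperbolic groups, Ding and Yang~\cite{DYa} reached this conclusion
for quotients of subexponential growth, and left the criterion open.
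For these metrics even the case $\Xi=\Pi$ of Bartholdi's question was
unsettled: it was not known whether spheres have size comparable to
$\omega^n$, the best bound for mapping class groups being
$n^C\omega^n$~\cite{DYa,DYb}.

We treat here all acylindrically hyperbolic groups, all finite
generating sets and all subgroups. We show first that~\eqref{eq:gri}
persists up to constants: $\omega-\alpha$ and $1-\nu$ have the same
order of magnitude, uniformly in $\Xi$.

More than that, the identity~\eqref{eq:bar} persists up to constants:
the ratio of $F(t)$ to $G(\omega t/d)$ is bounded above and below on
$[0,1/\omega]$, again uniformly in $\Xi$.

Finally, when $\Xi$ is normal, the relation descends to the
coefficients. The proportion of the ball of radius $n$ occupied by
$\Xi$ decays like the return probability of the random walk on
$\Pi/\Xi$. To our knowledge all three comparisons are new already for
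general hyperbolic groups. Examples show that the first one cannot be
turned into an asymptotic equality, and that each half of it fails for
some finitely generated groups.

\section{Main Result}
We write $|g|$ for the length of $g\in\Pi$ with respect to $S$, $B_n$
for the ball of radius $n$, and $s_n$ for the number of elements of
length $n$. Since $s_{m+n}\le s_ms_n$, the limit
$\omega=\lim\sqrt[n]{s_n}$ exists and $s_n\ge\omega^n$. We write
$p_n=g_n/d^n$; this is the return probability of the simple random
walk on $\Xi\backslash\Pi$.

\begin{defn}[Acylindrical Hyperbolicity, \cite{Osi}]
  An isometric action is \emph{acylindrical} if for every $r$ there
  are $K$ and $N$ such that, given two points at distance at least
  $K$, at most $N$ group elements move both of them by at most $r$. A
  group is \emph{acylindrically hyperbolic} if it is not virtually
  cyclic and acts acylindrically, with unbounded orbits, on a geodesic
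  hyperbolic space.
\end{defn}
The class contains the non-elementary hyperbolic and relatively
hyperbolic groups, the mapping class groups of closed surfaces of
positive genus, and the groups $\operatorname{Out}(\mathbb F_n)$ for
$n\ge2$. Its members contain non-abelian free subgroups, so
$\omega>1$.

\begin{thm}\label{thm:main}
  Let $\Pi$ be an acylindrically hyperbolic group with a finite
  symmetric generating set $S$. There is a constant $C$ such that, for
  every subgroup $\Xi<\Pi$,
  \begin{gather}
    C^{-1}G(\omega t/d)\le F(t)\le C\,G(\omega t/d)\qquad\text{for all }t\in[0,1/\omega],\label{eq:a}\\
    C^{-1}(1-\nu)\le1-\alpha/\omega\le C(1-\nu).\label{eq:b}
  \end{gather}
  If $\Xi$ is normal, there is also an integer $N$, depending on
  $\Xi$, such that
  \begin{equation}\label{eq:c}
    N^{-1}p_{2Nn}\le\frac{|\Xi\cap B_n|}{|B_n|}\le Np_{2\lfloor n/N\rfloor}\qquad\text{for all }n\ge1.
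  \end{equation}
\end{thm}
At $t=1/\omega$ the terms of~\eqref{eq:a} may be infinite. Behind
these inequalities lies an exact formula.

\begin{defn}[Normal Words, Thin Languages]
  Fix an order on $S$. The \emph{normal word} of $g\in\Pi$ is the
  lexicographically first of its shortest representatives; we identify
  it with $g$. The set $\cL$ of normal words is closed under taking
  subwords. A subset $\mathcal A\subset\cL$ is \emph{thin} if
  $\sum_{w\in\mathcal A}t^{|w|}$ converges for some $t>1/\omega$.
\end{defn}

\begin{thm}\label{thm:renewal}
  For $(\Pi,S)$ as in Theorem~\ref{thm:main}, there are $J\ge1$ and
  thin sets $\cL_0,\cI_j,\cC_j,\cT_j$ such that
  $$\cL=\cL_0\sqcup\bigsqcup_{j=1}^J\cI_j\,\cC_j^*\,\cT_j,$$
  all factorizations being unique. Moreover, for each $j$:
  \begin{enumerate}
  \item $\cC_j^*\subset\cL$, and $\sum_{\gamma\in\cC_j}\omega^{-|\gamma|}=1$;
  \item the subgroup $H_j$ generated by $\cC_j$ has finite index in $\Pi$;
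  \item $\sum_{\gamma\in\cC_j}\omega^{-|\gamma|}\chi(\gamma)=0$ for
    every homomorphism $\chi:H_j\to\R$.
  \end{enumerate}
\end{thm}
Writing $\mathcal A(t)=\sum_{w\in\mathcal A}t^{|w|}w\in\Z[\Pi][[t]]$,
we thus have for the complete growth series
\begin{equation}\label{eq:exact}
  Z(t):=\sum_{g\in\Pi}t^{|g|}g=\cL_0(t)+\sum_{j=1}^J\cI_j(t)\,\frac1{1-\cC_j(t)}\,\cT_j(t).
\end{equation}
Like Bartholdi's theorem, this turns a count of reduced paths into a
count of unrestricted paths with new labels, in all Schreier graphs at
once. At $t=1/\omega$ the new labels describe centred random walks
with exponential tails.

Section~\ref{sec:appl} contains applications.
Section~\ref{sec:geom} collects the geometry we need.
Theorem~\ref{thm:renewal} is proved in Section~\ref{sec:renewal}, and
Theorem~\ref{thm:main} in Section~\ref{sec:main}. The examples of
Section~\ref{sec:ex} show the limits of the result. Until then $\Pi$
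is acylindrically hyperbolic and $S$ is arbitrary.

\section{Applications to Random Walks and Growth}\label{sec:appl}
\subsection{Applications to Random Walks}
The facts on random walks used here can be found in~\cite{Woe}. By
Kesten's criterion, $\nu=1$ if and only if the Schreier graph is
amenable. So~\eqref{eq:b} answers the question of~\cite{DYa}:

\begin{cor}
  A subgroup $\Xi<\Pi$ has $\alpha=\omega$ if and only if the graph
  $\Xi\backslash\Pi$ is amenable.
\end{cor}
For instance, the Torelli group grows strictly more slowly than the
mapping class group in every word metric of the latter.

\begin{cor}
  The supremum of $\alpha$ over the subgroups of infinite index is
  less than $\omega$ if and only if every amenable action of $\Pi$ on
  a countable set has a finite orbit. This condition does not depend
  on $S$, and holds if $\Pi$ has property~\textup{(T)}.
\end{cor}
\begin{proof}
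  Decomposing an action into orbits, we see that the second condition
  says that $\sup\nu<1$ over the subgroups of infinite index. Now
  apply~\eqref{eq:b}.
\end{proof}
For hyperbolic groups this is due to Skenderi and Yehuda~\cite{SY},
building on~\cite{CDS,CDST}. Next we take $t=1/\omega$
in~\eqref{eq:a}, and insert in~\eqref{eq:c} the known return
probabilities.

\begin{cor}
  The series $\sum_{g\in\Xi}\omega^{-|g|}$ diverges if and only if the
  graph $\Xi\backslash\Pi$ is recurrent. If $\Xi$ is normal, with
  quotient $\Gamma$, then:
  \begin{enumerate}
  \item the series diverges if and only if $\Gamma$ is virtually
    $\Z^k$ with $k\le2$;
  \item if $\Gamma$ has polynomial growth of degree $k$, then
    $|\Xi\cap B_n|\asymp n^{-k/2}|B_n|$;
  \item if $\Gamma$ is polycyclic of exponential growth, then
    $\log\big(|B_n|/|\Xi\cap B_n|\big)\asymp n^{1/3}$.
  \end{enumerate}
\end{cor}
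Results of this kind for abelian covers in negative curvature go back
to Rees~\cite{Ree} and to Pollicott and Sharp~\cite{PSh};
see~\cite{HL} for recurrence of Schreier graphs of Kleinian groups.

\subsection{Applications to Growth Series}
\begin{cor}\label{cor:growth}
  The series $\sum s_nt^n$ extends meromorphically to a disc of radius
  larger than $1/\omega$. There are a periodic sequence $c_n\ge1$ and
  a number $\omega_1<\omega$ such that
  $$s_n=c_n\omega^n+O(\omega_1^n).$$
\end{cor}
\begin{proof}
  Send all group elements to $1$ in~\eqref{eq:exact}. The series of
  thin sets are holomorphic beyond the radius $1/\omega$. For
  $|t|\le1/\omega$, the $j$th denominator vanishes only if
  $(\omega t)^{|\gamma|}=1$ for all $\gamma\in\cC_j$, and then its
  derivative does not vanish. So the poles of smallest modulus are
  simple, and at each of them $\omega t$ is a root of unity.
\end{proof}
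Ding and Yang showed that $B_n$ meets $\asymp|B_n|/n$ conjugacy
classes, and deduced that the conjugacy growth series is
transcendental provided $|B_n|\asymp\omega^n$
\cite[Corollary~1.6]{DYb}. Their hypothesis is therefore always
satisfied, which completes the proof of a conjecture of Antol\'\i n
and Ciobanu~\cite{AC}:
\begin{cor}
  The conjugacy growth series of $(\Pi,S)$ is transcendental over
  $\mathbb Q(t)$.
\end{cor}

\section{Paths and Quasi-Trees}\label{sec:geom}
The letters $c$ and $C$ denote positive constants that may change from
line to line. We rely on three published results.
\begin{itemize}
\item The group $\Pi$ has a generating set, usually infinite, whose
  Cayley graph is quasi-isometric to a tree and carries an acylindrical
  non-elementary action of $\Pi$ (Balasubramanya~\cite{Bal}).
\item A geodesic space that is quasi-isometric to a tree admits a map
  to a tree changing distances by a bounded additive error
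  (Kerr~\cite{Ker}).
\item For an acylindrical non-elementary action on a hyperbolic space,
  every subgroup that has finite index, or is infinite and normal,
  contains infinitely many pairwise independent loxodromic elements
  (Osin~\cite[Theorem~1.1 and \S7]{Osi}).
\end{itemize}
We add $S$ to the generating set of the first item, which is a
bi-Lipschitz change. Let $\delta$ be the resulting word metric, and put
$\delta(g)=\delta(1,g)\le|g|$. We obtain a map $x\mapsto\dot x$ from
$\Pi$ to a metric tree, and a constant $\kappa\ge1$, such that the
distance from $\dot x$ to $\dot y$ differs from $\delta(x,y)$ by at
most $\kappa$. The segment from $\dot x$ to $\dot y$ is written
$[x,y]$.

The words \emph{path} and \emph{geodesic} always refer to the Cayley
graph of $(\Pi,S)$, and $x,y$ are \emph{$R$-close} if
$|x^{-1}y|\le R$. If $(x_0,\dots,x_n)$ is a path, every point of
$[x_0,x_n]$ lies on some $[x_{i-1},x_i]$, hence within $\kappa+1$ of
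some $\dot x_i$.

Acylindricity is used in the following form: for every $r$ there is a
$K_r$ such that
\begin{equation}\label{eq:acyl}
  \{b\in\Pi:\ \delta(b)\le r,\ \delta(h,bh')\le r\}\quad
  \text{is finite whenever }\delta(h)\ge K_r.
\end{equation}
Indeed, if $b$ and $b_0$ belong to this set, then $bb_0^{-1}$ moves
both $1$ and $h$ by at most $2r$.

\subsection{Paths Above a Common Segment}
Two paths that cross a segment of the tree quickly must approach each
other. This principle underlies the deviation inequalities of Mathieu
and Sisto~\cite{MSi}.

\begin{lem}\label{lem:cross}
  There is a $K$, and for every $\Lambda>0$ an integer
  $R=R(\Lambda)\ge1$, with the following property. Let
  $(x_0,\dots,x_n)$ and $(y_0,\dots,y_m)$ be paths such that
  $[x_0,x_n]\cap[y_0,y_m]$ has length $\ell$. Then there are at least
  $$\frac\ell K-1-\frac{n+m}\Lambda$$
  pairs $(i,j)$, no two with the same $i$ or the same $j$, such that
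  $x_i$ and $y_j$ are $R$-close.
\end{lem}
\begin{proof}
  Put $r=3\kappa+2$ and $K=K_r+r$. Reversing one path if necessary, we
  assume that the two segments induce the same orientation on their
  intersection. Mark on it successive points $q_0,\dots,q_M$, spaced by
  $K$, where $M=\lfloor\ell/K\rfloor$. Let $i(k)$ be the least $i$
  with $q_k\in[x_0,x_i]$. Then $\dot x_{i(k)}$ is within $\kappa+1$ of
  $q_k$, and $i(k)$ is strictly increasing. Define $j(k)$ likewise.

  For all but at most $(n+m)/\Lambda$ values of $k<M$, both
  $i(k+1)-i(k)$ and $j(k+1)-j(k)$ are at most $\Lambda$. For such a $k$
  put
  $$h=x_{i(k)}^{-1}x_{i(k+1)},\qquad h'=y_{j(k)}^{-1}y_{j(k+1)},\qquad b=x_{i(k)}^{-1}y_{j(k)}.$$
  Then $\delta(h)\ge K_r$, and $b$ lies in the set~\eqref{eq:acyl}.
  Since $|h|,|h'|\le\Lambda$, this leaves finitely many possibilities
  for $b$.
\end{proof}

\begin{defn}[Progress]
  A geodesic $(x_0,\dots,x_n)$ \emph{$\lambda$-progresses at} the index
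  $o$ if $\delta(x_j,x_k)\ge\lambda(k-j)-1/\lambda$ whenever
  $j\le o\le k$.
\end{defn}

\begin{lem}\label{lem:neck}
  Given $\lambda>0$ and $C_1$, there is an $R_1$ with the following
  property. Let $(x_0,\dots,x_n)$ and $(y_0,\dots,y_m)$ be geodesics
  with $x_0=y_0$, the first of which $\lambda$-progresses at $o$.
  \begin{enumerate}
  \item If $x_n$ and $y_m$ are $1$-close, then $x_o$ is $R_1$-close to
    some $y_j$.
  \item If $o=n$, $m\le n+C_1$, and $\delta(x_n,y_l)\le C_1$ for some
    $l$, then $x_n$ and $y_m$ are $R_1$-close.
  \end{enumerate}
\end{lem}
\begin{proof}
  Put $\Lambda=4K/\lambda$, $R=R(\Lambda)$ and $C'=C_1+2R$. Let
  $j\le o\le k$, and let $\pi$ be a path of length at most $k-j+C'$
  whose ends are at $\delta$-distance at most $C'$ from $x_j$ and $x_k$
  respectively. Suppose that no $x_i$ with $j<i<k$ is $R$-close to a
  vertex of $\pi$. The two tree segments share a length at least
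  $\lambda(k-j)-O(1)$, so Lemma~\ref{lem:cross} gives
  $2\ge\lambda(k-j)/2K-O(1)$. Thus $k-j$ is bounded in terms of
  $\lambda$ and $C_1$.

  For (1), let $j\le o\le k$ be the indices nearest to $o$ for which
  $x_j$ and $x_k$ are $R$-close to vertices of the second geodesic, and
  let $\pi$ be the part of that geodesic joining these vertices.

  For (2), take $k=n$, and let $j$ be the last index for which $x_j$ is
  $R$-close to some $y_{j'}$ with $j'\le l$. Then $j'\ge j-R$, so
  $m-j'\le n-j+C'$. Taking $\pi=(y_{j'},\dots,y_l)$ bounds $n-j$, and
  hence also $m-j'$.
\end{proof}

The next lemma is a variant of the anchored length estimate of Ding
and Yang~\cite{DYb}.

\begin{lem}\label{lem:add}
  Let $\eps>0$ and let $L$ be large enough. If $w=w_1\cdots w_m$ is a
  geodesic word and all $|w_k|\le L$, then
  $\delta(w)\ge\sum_k\delta(w_k)-\eps Lm$.
\end{lem}
\begin{proof}
  Put $z_k=w_1\cdots w_k$ and $I_k=[z_{k-1},z_k]$. Let
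  $\Lambda=20K/\eps$ and $R=R(\Lambda)$. As $w$ is geodesic, at most
  $R+1$ vertices of its $k$th piece are $R$-close to its $l$th piece,
  for $k\neq l$. By Lemma~\ref{lem:cross} the length of $I_k\cap I_l$
  is at most $K(R+2)+\eps L/10$. For large $L$ this is at most
  $\theta=\eps L/5$.

  The segment $[1,z_k]$ is obtained from $[1,z_{k-1}]$ by erasing a
  terminal arc contained in $I_k$, and appending the rest of $I_k$. So
  it is a concatenation of arcs, each contained in one of
  $I_1,\dots,I_k$. If the $k$th step erases $j_k$ of these arcs
  entirely, it erases a length at most $(j_k+1)\theta$. Each step
  creates at most one arc, so $\sum j_k\le m$. The length of $[1,z_m]$
  is therefore at least the total length of the $I_k$ minus
  $4m\theta$. Returning to $\delta$ costs $(m+1)\kappa$, which is at
  most $m\theta$ for large $L$.
\end{proof}

\subsection{Straight Sequences}
Put $(g|h)=\frac12(\delta(g)+\delta(h)-\delta(g,h))$. For every $z$,
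this differs from the length of $[z,zg]\cap[z,zh]$ by at most
$3\kappa/2$. Hence $(h|h')\ge\min\{(g|h),(g|h')\}-3\kappa$.

\begin{defn}[Schottky Sets, Straight Sequences]
  A \emph{Schottky set} is a finite set $\Phi\subset\Pi$, together
  with a constant $D$, such that for all distinct $a,a'\in\Phi$
  $$(a|a'),\ (a^{-1}|a'^{-1})\le D-3\kappa,\qquad
  \delta(a)>\max\{2D+4\kappa,\,K_{5D+8\kappa}\}.$$
  A sequence $(h_1,\dots,h_m)$ in $\Pi$ is then \emph{straight} if
  $(h_i^{-1}|h_{i+1})\le D$ for $i<m$, and $\delta(h_i)>2D+4\kappa$
  for $1<i<m$.
\end{defn}
High powers of independent loxodromic elements form a Schottky set. So
every finite-index subgroup and every infinite normal subgroup
contains Schottky sets of all cardinalities. For a given $g$, at most
one $a\in\Phi$ has $(g|a)>D$, and at most one has $(g|a^{-1})>D$. In
particular, if $|\Phi|\ge3$ then for all $g,h$ there is an $a\in\Phi$
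making $(g,a,h)$ straight.

\begin{lem}\label{lem:pin}
  Fix a Schottky set $\Phi$, and put $D_1=D+3\kappa/2$.
  \begin{enumerate}
  \item If a straight sequence has product $x$, and $z$ is the product
    of an initial part of it, then $\dot z$ is within $D_1$ of
    $[1,x]$.
  \item There is a finite set $E\subset\Pi$ with the following
    property. If two straight sequences $(g,a,\dots)$ and
    $(g',a,\dots)$ have the same product, with $a\in\Phi$ and
    $\delta(g)=\delta(g')$, then $g^{-1}g'\in E$.
  \end{enumerate}
\end{lem}
\begin{proof}
  The partial products define a chain of segments in the tree.
  Consecutive segments overlap by at most $D_1$, and all but the first
  and last are longer than $2D_1$. Removing the overlaps therefore
  leaves the segment $[1,x]$, which proves~(1).

  It follows that partial products $z,z'$ of two straight sequences
  with the same product satisfy
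  $\delta(z,z')\le|\delta(z)-\delta(z')|+3D_1+3\kappa$. In~(2) we have
  $|\delta(ga)-\delta(g'a)|\le2D$. So $\delta(g,g')$ and
  $\delta(ga,g'a)$ are at most $5D+8\kappa$, and~\eqref{eq:acyl}
  applies with $h=h'=a$.
\end{proof}

\section{Proof of Theorem~\ref{thm:renewal}}\label{sec:renewal}
\subsection{The Size of Spheres}
Bounding growth by means of free subsemigroups is a standard device;
see~\cite{Yan}. We apply it to the spheres of $\delta$, which are
usually infinite, weighting their elements by their $S$-length.

\begin{lem}\label{lem:sphere}
  There is a $C$ such that $\sum_{\delta(g)=r}\omega^{-|g|}\le C$ for
  all $r$. Consequently there is a $C_0\ge1$ with $s_n\le C_0\omega^n$
  for all $n$.
\end{lem}
\begin{proof}
  Take a Schottky set with three elements, and suppose first that
  $r>2D+4\kappa$. To each $g$ with $\delta(g)=r$ assign an $a\in\Phi$
  with $(g^{-1}|a)\le D$ and $(a^{-1}|g)\le D$. The graph joining
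  distinct $g,g'$ when $g^{-1}g'\in E\cup E^{-1}$ has bounded degree.
  Colouring it, we divide the sphere into a bounded number of classes
  $A$, such that $a$ is constant on $A$ and $g^{-1}g'\notin E$ for
  distinct $g,g'\in A$.

  For $h_i\in A$ the sequences $(h_1,a,\dots,h_k,a)$ are straight. By
  Lemma~\ref{lem:pin} and induction on $k$, their products are
  distinct. So for $t<1/\omega$ and every $k$,
  $$\Big(\sum_{g\in A}t^{|g|+|a|}\Big)^k\le\sum_ns_nt^n<\infty.$$
  The sum in parentheses is thus at most $1$, and we let $t$ tend to
  $1/\omega$. A sphere of small radius is carried into finitely many
  spheres of large radius by a fixed right translation, so the bound
  holds for all $r$.

  Now put $e_n=s_n\omega^{-n}$. Since $\delta(g)\le|g|$, we have
  $e_0+\dots+e_n\le C(n+1)$. Also
  $\sqrt{e_n}\le\sqrt{e_me_{n-m}}\le(e_m+e_{n-m})/2$ for $0\le m\le n$.
  Averaging over $m$ gives $\sqrt{e_n}\le C$.
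\end{proof}

\subsection{Cuts}
We decompose normal words much as self-avoiding walks are decomposed
into irreducible bridges~\cite{MSl}. Put $\theta=(4C_0)^{-3}$. By
Lemma~\ref{lem:sphere},
$$\sum_{L=n+1}^{2n}\omega^{-L}\,\#\{g:\ |g|=L,\ \delta(g)<\beta L\}\le C(2\beta n+1).$$
So for a small $\beta>0$ there are arbitrarily large $L$ such that at
most $\theta\omega^L$ elements of length $L$ have $\delta(g)<\beta L$.
We fix such an $L$, for which Lemma~\ref{lem:add} holds with
$\eps=\beta/4$.

\begin{defn}[Cuts]
  Divide a word into $m$ \emph{blocks} of length $L$, followed by a
  remainder of length less than $L$. A block $b$ is \emph{slow} if
  $\delta(b)<\beta L$, and \emph{fast} otherwise. The \emph{height}
  $h(i)$ is the number of fast blocks minus the number of slow blocks
  among the first $i$. An index $i\in\{0,\dots,m\}$ is a \emph{cut} if
  $$h(j)\le h(i)\le h(k)\qquad\text{whenever }0\le j\le i\le k\le m.$$
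  The word is a \emph{left word} if $m$ is a cut and the remainder is
  empty, and a \emph{right word} if $0$ is a cut. It is
  \emph{primitive} if it has no cut $i$ with $0<i<m$. A \emph{bridge}
  is a non-empty primitive word that is both left and right.
\end{defn}
If $v$ is a left word and $w$ a right word, the cuts of $vw$ are
exactly those coming from $v$ and from $w$. A word that has a cut is
therefore, in a unique way, a product
\begin{equation}\label{eq:fact}
  v\,w_1\cdots w_k\,v'\qquad(k\ge0)
\end{equation}
of a left word with a single cut, of bridges, and of a right word with
a single cut.

The second assertion below is close to the growth gap for elements of
small displacement in~\cite{DYb}.

\begin{lem}\label{lem:cut}
  There is a $\lambda>0$ such that a geodesic word with a cut $i$
  $\lambda$-progresses at the index $iL$. The primitive normal words
  form a thin set.
\end{lem}
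\begin{proof}
  Let $j\le iL\le k$. The subword between $j$ and $k$ contains
  $m'\ge(k-j)/L-2$ whole blocks, and at least half of them are fast.
  By Lemma~\ref{lem:add} its $\delta$-length is at least
  $$m'\beta L/2-(m'+2)\beta L/4\ge\beta(k-j)/4-\beta L.$$

  If a fast block is the only block passing between two consecutive
  heights, then both its ends are cuts. This cannot happen in a
  primitive word with $m\ge2$. Since passages between two consecutive
  heights alternate in direction, such a word has at most twice as many
  fast blocks as slow ones. The number of primitive normal words with
  $m\ge2$ blocks is therefore at most
  \[|B_L|\,2^mC_0^m\theta^{m/3}\omega^{Lm}=|B_L|\,2^{-m}\omega^{Lm}.\qedhere\]
\end{proof}

\subsection{Types}
The \emph{type} of a normal left word $v$ is the set of right words
$w$ such that $vw$ is normal. Restricting attention to left and right
words lets us imitate Cannon's argument for hyperbolic
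groups~\cite{Can}.

\begin{lem}
  There are finitely many types.
\end{lem}
\begin{proof}
  Let $v$ be a normal left word and $w$ a normal right word, and take
  $R_1$ from Lemma~\ref{lem:neck}(1).

  Suppose $vw$ is not geodesic. Let $w'$ be the longest prefix of $w$
  with $vw'$ geodesic, and let $s$ be the next letter. By
  Lemma~\ref{lem:cut}, $vw'$ $\lambda$-progresses at $|v|$. So a
  geodesic from $1$ to $vw's$ passes through some $vb$ with
  $|b|\le R_1$, and
  $$|vb|+|b^{-1}w|<|v|+|w|.$$
  Conversely, this inequality implies that $vw$ is not geodesic.

  Suppose $vw$ is geodesic but not normal. The normal word of the
  element $vw$ has a vertex $R_1$-close to $v$, so its prefix of
  length $|v|$ represents some $vb$ with $|b|\le2R_1$. Then
  $|vb|=|v|$ and $|b^{-1}w|=|w|$. Moreover the normal word of $vb$
  strictly precedes $v$, because $w$ is normal. Conversely, these three
  conditions imply that $vw$ is not normal.

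  The type of $v$ is thus determined by finitely many data: for each
  $b$ with $|b|\le2R_1$, the bounded integer $|vb|-|v|$, and whether
  the normal word of $vb$ precedes $v$.
\end{proof}

Form a directed graph whose vertices are the types. For each bridge
$w$ in a type $T$, put an edge labelled $w$ from $T$ to
$\{w'\text{ right}:ww'\in T\}$; this is the type of $vw$ whenever $v$
has type $T$. The word~\eqref{eq:fact} is normal if and only if $v$ is
normal and $w_1,\dots,w_k$ label a walk from the type of $v$ to a type
containing $v'$. Labels of walks are normal words, both left and right,
and a walk is determined by its origin and its label.

Let $M(t)$ be the finite matrix whose $(T,T')$ entry is the sum of
$t^{|w|}$ over the edges from $T$ to $T'$. By Lemma~\ref{lem:cut} its
entries converge for some $t>1/\omega$. By Lemma~\ref{lem:sphere},
\begin{equation}\label{eq:pole}
  \text{the entries of }\sum_kM(t)^k\text{ are at most }\frac{C_0}{1-\omega t}\quad\text{for }0\le t<1/\omega.
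\end{equation}
So $M(1/\omega)$ has spectral radius at most $1$. Consider the strongly
connected components on which it has spectral radius exactly $1$, and
choose one vertex in each; call these $T_1,\dots,T_J$. By the
Perron--Frobenius theorem, deleting these vertices leaves a matrix of
spectral radius less than $1$, and this remains true for $t$ slightly
larger than $1/\omega$. Hence the labels of the walks with no $T_j$ as
an interior vertex form a thin set.

Let $\cC_j$ be the set of labels of first-return walks at $T_j$. It is
thin, and $\cC_j^*\subset\cL$. On the component of $T_j$, the matrix
$M(1/\omega)$ is diagonally conjugate to an irreducible stochastic
matrix. As finite irreducible Markov chains are recurrent,
$\sum_{\gamma\in\cC_j}\omega^{-|\gamma|}=1$. It follows that
$\sum_{w\in\cC_j^*}t^{|w|}\ge c/(1-\omega t)$. Just as for hyperbolic
groups~\cite{CF}, there is then no walk from $T_i$ to $T_j$ with
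$i\neq j$: it would produce an entry at least $c/(1-\omega t)^2$
in~\eqref{eq:pole}, for $t$ near $1/\omega$.

Let $\cL_0$ consist of the normal words that have no cut, or whose walk
meets no $T_j$. The walk of any other normal word meets exactly one
$T_j$. We split the word at the first and last visits, and let $\cI_j$
and $\cT_j$ be the sets of prefixes and suffixes so obtained. All these
sets are thin, and $J\ge1$ because $\cL$ is not. This proves the
decomposition and assertion~(1) of Theorem~\ref{thm:renewal}. By
Lemma~\ref{lem:cut} we also have:
\begin{equation}\label{eq:ends}
  \text{every word of $\cC_j^*$ $\lambda$-progresses at both of its ends.}
\end{equation}

\subsection{The Group Generated by the Loops}\label{subs:loops}
Fix $j$, and write $\cC=\cC_j$ and $H=H_j$. For hyperbolic groups, a
statement similar to~(2) appears in~\cite{GTT}. We derive both~(2)
and~(3) from one pigeonhole argument. Call $A\subset\Pi$ \emph{thick}
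if $\sum_{g\in A\cap B_n}\omega^{-|g|}\ge cn$ for some $c>0$ and all
large $n$. Translates and inverses of thick sets are thick.

\begin{lem}\label{lem:collide}
  Let $A,A'$ be thick, and let $\Phi$ be a Schottky set with three
  elements. There is a $c>0$ such that, for all large $n$, there are
  straight sequences $(g,a,h)$ and $(g',a,h')$ with the same product
  and with
  $$g,g'\in A\cap B_n,\qquad a\in\Phi,\qquad h,h'\in A'\cap B_n,\qquad\delta(g')-\delta(g)\ge cn.$$
\end{lem}
\begin{proof}
  For each $g\in A\cap B_n$ and $h\in A'\cap B_n$ choose $a$ making
  $(g,a,h)$ straight. The sum of $\omega^{-|gah|}$ over all these pairs
  is at least $cn^2$, whereas $\sum_{|x|\le2n+C}\omega^{-|x|}\le Cn$.
  So at least $cn$ pairs have the same $a$ and the same product. Their
  first terms are distinct, and by Lemma~\ref{lem:pin} at most $|E|$ of
  them have a given $\delta$-length.
\end{proof}

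Let $\gamma_1,\gamma_2,\dots$ be independent elements of $\cC$ with law
$\mu(\gamma)=\omega^{-|\gamma|}$. The word $\gamma_1\gamma_2\cdots$
spells a geodesic ray $(x_i)$ from $1$. We call the lengths
$|\gamma_1\cdots\gamma_k|$ \emph{renewal times}; at these times
$x_i\in H$. A word $g\in\cC^*$ occurs as a partial product
$\gamma_1\cdots\gamma_k$ with probability $\omega^{-|g|}$. The
following limits hold almost surely.
\begin{itemize}
\item[(a)] $|\gamma_1\cdots\gamma_k|/k$ tends to a finite constant,
  and $\delta(x_i)/i$ tends to a constant $\lambda_0>0$.
\item[(b)] The proportion of indices $i\le n$ lying in a factor
  $\gamma_k$ longer than $R_0$ tends to a constant $\eta(R_0)$, and
  $\eta(R_0)\to0$ as $R_0\to\infty$.
\item[(c)] Let $y$ be a point of a right $\Pi$-set and $Y_1$ a finite
  subset. If the orbit $yH$ is infinite or disjoint from $Y_1$, the
  proportion of $k\le n$ with $y\gamma_1\cdots\gamma_k\in Y_1$ tends to
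  $0$.
\end{itemize}
Here (a) and (b) follow from the law of large numbers, Kingman's
subadditive theorem and~\eqref{eq:ends}. For (c), note that when $yH$
is infinite, $\mu$ fixes no non-zero vector of $\ell^2(yH)$, since such
a vector would be $H$-invariant. By the mean ergodic theorem the
expected proportion tends to $0$. The frequency of visits of a Markov
chain to a state converges almost surely, so its limit is $0$.

Given finitely many almost sure limits including (a), Egorov's theorem
provides an event $\Omega$ of positive probability on which they are
uniform. Let $A_\Omega$ be the set of all partial products of sequences
in $\Omega$. This set is thick: the sum
$\sum_{g\in A_\Omega\cap B_n}\omega^{-|g|}$ is the expected number of
partial products lying in $A_\Omega\cap B_n$, and on $\Omega$ this
number is at least $cn$.

\begin{proof}[Proof of Theorem~\ref{thm:renewal}(2)]
  Put $\Lambda=8K/\lambda_0$ and $R=R(\Lambda)$, and choose $R_0$ with
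  $\eta(R_0)\le1/\Lambda$. Suppose that $Y=H\backslash\Pi$ is infinite.
  Let $Y_1$ be the image of $B_{R+2R_0}$ in $Y$, and let $Y_0$ be the
  union of the finite $H$-orbits meeting $Y_1$; it is finite. Fix a
  Schottky set $\Phi$ with three elements. A group is not a finite union
  of cosets of subgroups of infinite index~\cite{Neu}, so there is a
  $b\in\Pi$ with $Hab\notin Y_0$ for all $a\in\Phi$. Then (c) applies to
  the points $Hab$. Take $\Omega$ on which (a), (b) and these instances
  of (c) are uniform.

  Apply Lemma~\ref{lem:collide} to $A_\Omega$ and $bA_\Omega$. We get
  $x=gabh=g'abh'$, with $g,g',h,h'\in A_\Omega$ and
  $\ell=\delta(g')-\delta(g)\ge cn$. Let $(x_i)$ and $(y_j)$ be rays
  from $\Omega$ passing through $g'$ and $h$ respectively. By
  Lemma~\ref{lem:pin}(1), $\dot g$ is within $O(1)$ of $[1,g']$, and
  $\dot g'$ is within $O(1)$ of $[gab,x]$. So there are $i_0\le|g'|$ and
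  $j_0\le|h|$ with
  $$\delta(x_{i_0},g)=O(1),\qquad\delta(gab\,y_{j_0},g')=O(1).$$
  Consider the paths $(x_i)_{i_0\le i\le|g'|}$ and
  $(gab\,y_j)_{0\le j\le j_0}$. Their tree segments share a length
  $\ell+O(1)$, and by (a) each path has length $\ell/\lambda_0+o(n)$.

  Lemma~\ref{lem:cross} gives at least $3\ell/4K-o(n)$ pairs $(i,j)$ for
  which $x_i$ and $gab\,y_j$ are $R$-close. By (b), for all but
  $\ell/4K+o(n)$ of them, $i$ and $j$ are within $R_0$ of renewal times
  $i'$ and $j'$ of their rays. Since $g$ and $x_{i'}$ belong to $H$, we
  then have $Hab\,y_{j'}\in Y_1$. This happens for at least
  $(\ell/2K-o(n))/(2R_0+1)$ renewal times $j'\le n+O(1)$, contradicting
  (c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:renewal}(3)]
  As $H$ has finite index, $|\chi(h)|\le C|h|$ on $H$. Take $\Omega$ on
  which (a) and the law of large numbers for $\chi(\gamma_k)$ are
  uniform. On $A_\Omega$ we then have
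  $\chi(g)=\xi\,\delta(g)+o(|g|)$, where $\xi$ is a positive multiple of
  $\sum\mu(\gamma)\chi(\gamma)$.

  Apply Lemma~\ref{lem:collide} to $A_\Omega$ and $A_\Omega^{-1}$, with
  $\Phi\subset H$. We get $gah^{-1}=g'ah'^{-1}$ with
  $\ell=\delta(g')-\delta(g)\ge cn$. By Lemma~\ref{lem:pin}(1),
  $\delta(h')-\delta(h)=-\ell+O(1)$. The equality
  $\chi(g')-\chi(g)=\chi(h')-\chi(h)$ now reads
  $\xi\ell=-\xi\ell+o(n)$, so $\xi=0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
Let $Y=\Xi\backslash\Pi$, and let $\one$ be the indicator function of
its base point. The group $\Pi$ acts on the real space $\ell^2(Y)$ by
$(g\phi)(y)=\phi(yg)$, and we view finite measures on $\Pi$ as
operators. Put
$$P=\frac1d\sum_{s\in S}s,\qquad
\cE(\phi)=\scal{(1-P)\phi}\phi=\frac1{2d}\sum_{s\in S}\|s\phi-\phi\|^2.$$
For $0\le t<1/\omega$ we have
$$F(t)=\scal{Z(t)\one}\one,\qquad G(\omega t/d)=\scal{(1-\omega tP)^{-1}\one}\one.$$
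Recall that $1-\nu$ is the infimum of $\cE$ on unit vectors, and that
non-negative finitely supported vectors suffice~\cite{Woe}. No constant
depends on $\Xi$ until Subsection~\ref{subs:coeff}.

\subsection{Dirichlet Forms}
Let $\cC$, $H$ and $\mu$ be as in Subsection~\ref{subs:loops}, and put
$\mu_t=\cC(t)$, so that $\mu=\mu_{1/\omega}$. Since $H$ has finite
index, it is generated by a finite subset $\cC'\subset\cC$, and the
corresponding word length on $H$ is at most $C|\cdot|$. For
$t=(1-\eps)/\omega$ with $0\le\eps\le1$, define
\begin{gather*}
  \cE_H(\phi)=\sum_{\gamma\in\cC'}\|\gamma\phi-\phi\|^2,\qquad
  Q_H(\phi)=\eps\|\phi\|^2+\cE_H(\phi),\\
  Q(\phi)=\scal{(1-\omega tP)\phi}\phi=\eps\|\phi\|^2+(1-\eps)\cE(\phi).
\end{gather*}
We have $\cE\le2Q$ and $\|g\phi-\phi\|\le C|g|\,\cE(\phi)^{1/2}$, whence
$Q_H\le CQ$.

In the other direction, put $\tilde\phi=\sum_rr\phi$, where $r$ runs
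over representatives of $\Pi/H$, one of which is $1$. For $s\in S$ the
vector $s\tilde\phi-\tilde\phi$ is a sum of terms $r(h-1)\phi$, with $h$
in a fixed finite subset of $H$. Hence, for $\phi\ge0$,
\begin{equation}\label{eq:tilde}
  \tilde\phi\ge\phi,\qquad\cE(\tilde\phi)\le C\cE_H(\phi),\qquad Q(\tilde\phi)\le CQ_H(\phi).
\end{equation}

The measure $\mu$ need not be symmetric. In place of symmetry we use a
sector condition, as is usual for centred walks; compare~\cite{Mat}.

\begin{lem}\label{lem:sector}
  For all $\phi,\psi\in\ell^2(Y)$ and $0\le\eps\le1$,
  $$\scal{(1-\mu_t)\phi}\phi\ge cQ_H(\phi),\qquad
  \scal{(1-\mu_t)\phi}\psi^2\le CQ_H(\phi)Q_H(\psi).$$
\end{lem}
\begin{proof}
  The positive measure $\mu-\mu_t$ has mass $m\in[\eps,C\eps]$, and
  $$\scal{(1-\mu_t)\phi}\phi=m\|\phi\|^2+\frac12\sum_{\gamma\in\cC}t^{|\gamma|}\|\gamma\phi-\phi\|^2.$$
  This gives the first inequality; when $\eps\ge1/2$ the first term
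  suffices. The bound on $m$ also reduces the second inequality to the
  case $\eps=0$.

  Put $\zeta(h)=\scal{(h-1)\phi}\psi$ and
  $\Theta=\cE_H(\phi)^{1/2}\cE_H(\psi)^{1/2}$. We have
  $$\zeta(hh')-\zeta(h)-\zeta(h')=\scal{(h'-1)\phi}{(h^{-1}-1)\psi}.$$
  For a word $w$ over $\cC'^{\pm1}$ let $e(w)\in\R^{\cC'}$ be its vector
  of exponent sums. Let $\zeta_0$ be the linear form on $\R^{\cC'}$ that
  agrees with $\zeta$ on the basis $\cC'$. If $w$ has $k$ letters,
  induction on $k$ gives
  $$|\zeta(w)-\zeta_0(e(w))|\le k^2\Theta.$$
  Write each $\gamma\in\cC$ as such a word $w_\gamma$, with at most
  $C|\gamma|$ letters, and put $\bar e=\sum\mu(\gamma)e(w_\gamma)$. As
  $\mu$ has a finite second moment,
  $|\sum\mu(\gamma)\zeta(\gamma)-\zeta_0(\bar e)|\le C\Theta$.

  A linear form vanishing on $e(w)$ for all relations $w$ of $H$ defines
  a homomorphism $H\to\R$, so it vanishes on $\bar e$ by
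  Theorem~\ref{thm:renewal}(3). Thus $\bar e$ is a fixed finite linear
  combination of vectors $e(w)$ with $w$ a relation. For these
  $\zeta(w)=0$, and therefore $|\zeta_0(\bar e)|\le C\Theta$.
\end{proof}

\subsection{The Series}
We prove~\eqref{eq:a}. By monotone convergence we may assume $\eps>0$.
Consider the norm
$$\|\phi\|_*=\scal{(1-\omega tP)^{-1}\phi}\phi^{1/2}=\sup_{\psi\neq0}\frac{\scal\phi\psi}{Q(\psi)^{1/2}}.$$
We show more generally that
$c\|\phi\|_*^2\le\scal{Z(t)\phi}\phi\le C\|\phi\|_*^2$ for all
$\phi\ge0$.

Put $U=(1-\mu_t)^{-1}=\sum_{w\in\cC^*}t^{|w|}w$. By
Lemma~\ref{lem:sector},
\begin{equation}\label{eq:U}
  cQ_H(U\phi)\le\scal{U\phi}\phi,\qquad\scal\phi\psi^2\le CQ_H(U\phi)Q(\psi).
\end{equation}
Hence $\|\phi\|_*^2\le C\scal{U\phi}\phi\le C\scal{Z(t)\phi}\phi$, which
is the lower bound.

For $\phi',\psi\ge0$, \eqref{eq:tilde} gives
$\scal{\phi'}\psi\le\scal{\phi'}{\tilde\psi}\le C\|\phi'\|_*Q_H(\psi)^{1/2}$.
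Take $\psi=U\phi$. With $\phi'=\phi$ and~\eqref{eq:U} we find
$Q_H(U\phi)^{1/2}\le C\|\phi\|_*$, and then for every $\phi'\ge0$
$$\scal{U\phi}{\phi'}\le C\|\phi\|_*\|\phi'\|_*.$$
Next, $\|\phi\|^2\le2\|\phi\|_*^2$ and
$\scal{g\phi-\phi}\psi\le C|g|\,\|\phi\|\,Q(\psi)^{1/2}$, so
$\|g\phi\|_*\le C(1+|g|)\|\phi\|_*$. The $j$th term of~\eqref{eq:exact}
therefore contributes to $\scal{Z(t)\phi}\phi$ at most
$$C\sum_{v\in\cI_j,\ v'\in\cT_j}\omega^{-|v|-|v'|}(1+|v|)(1+|v'|)\,\|\phi\|_*^2.$$
This sum converges because $\cI_j$ and $\cT_j$ are thin. The term
$\cL_0(t)$ contributes at most $C\|\phi\|^2$. This proves the upper
bound.\qed

\subsection{The Growth Rates}
We begin with the first inequality of~\eqref{eq:b}, and may assume
$\nu<1$. By~\eqref{eq:tilde}, $\cE_H(\phi)\ge c(1-\nu)\|\phi\|^2$ for
$\phi\ge0$. Take now $t=(1+\eps)/\omega$, with $\eps>0$ so small that
the series of all our thin sets converge beyond $t$. Then $\mu_t-\mu$
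has mass at most $C\eps$, and Lemma~\ref{lem:sector} for $\mu$ gives
$$\scal{\mu_t\phi}\phi\le\big(1-c(1-\nu)+C\eps\big)\|\phi\|^2\qquad(\phi\ge0).$$
Choose $\eps$ to be a small constant times $1-\nu$. Since $\mu_t$ has
non-negative coefficients, its numerical radius on the complexified
space is then less than $1$, and so is its spectral radius. This holds
for every $j$, so $F(t)<\infty$ by~\eqref{eq:exact}. Thus
$\alpha\le\omega/(1+\eps)$, as required.

For the second inequality we must produce many elements of $\Xi$. We
assemble them from the following pieces.

\begin{lem}\label{lem:W}
  There are $c_1>0$ and $R_2$, and for every integer $\ell\ge1$ a set
  $A_\ell\subset\cC^*$ of words with lengths in $[\ell,\ell+R_2]$, with
  the following properties.
  \begin{enumerate}
  \item The measure $W=\sum_{g\in A_\ell}\omega^{-|g|}g$ has mass at
    most $1$, and $\|W\phi-\phi\|\le\|\phi\|/10$ whenever
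    $\cE(\phi)\le c_1\|\phi\|^2/\ell$.
  \item Given a Schottky set, there is a $C$ such that, for all $\ell$
    and $x$, at most $C$ elements of $A_\ell\cup A_\ell^{-1}$ begin a
    straight sequence with product $x$.
  \end{enumerate}
\end{lem}
\begin{proof}
  Let $\rho$ be the law of the first partial product
  $\gamma_1\cdots\gamma_k$ of length greater than $\ell$. On its support
  $\rho(g)=\omega^{-|g|}$. The measure
  $V=\sum_{g\in\cC^*,\,|g|\le\ell}\omega^{-|g|}g$ has mass at most
  $\ell+1$, and $1-\rho=V(1-\mu)$. Let $\psi$ be a unit vector. By
  Lemma~\ref{lem:sector} with $\eps=0$,
  $$c\,\cE_H(V^*\psi)\le\scal{(1-\mu)V^*\psi}{V^*\psi}=\scal{(1-\rho)V^*\psi}\psi\le2(\ell+1),$$
  and then
  $$\scal{(1-\rho)\phi}\psi^2=\scal{(1-\mu)\phi}{V^*\psi}^2\le C\ell\,\cE(\phi).$$
  So $\|\rho\phi-\phi\|\le\|\phi\|/20$ if $c_1$ is small. The mass that
  $\rho$ gives to words longer than $\ell+R_2$ is at most
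  $\sum_{i\ge R_2}\mu\{|\gamma|>i\}$, which is below $1/20$ for large
  $R_2$. We let $A_\ell$ be the rest of the support; this proves~(1).

  Let $g$ and $g'$ be two elements as in~(2). By Lemma~\ref{lem:pin}(1),
  after exchanging them if necessary, $\dot g$ is within $D_1$ of
  $[1,g']$. So a geodesic from $1$ to $g'$ has a vertex at bounded
  $\delta$-distance from $g$. By~\eqref{eq:ends} some geodesic from $1$
  to $g$ $\lambda$-progresses at its end, and $|g'|\le|g|+R_2$.
  Lemma~\ref{lem:neck}(2) now bounds $|g^{-1}g'|$.
\end{proof}

To count the products of such pieces in which nothing cancels, we use
Bartholdi's formula with an arbitrary notion of bump. In this form it
is an instance of the cluster method of Goulden and Jackson~\cite{GJ}.

\begin{prop}\label{prop:bump}
  In a finite directed graph with weighted edges, declare some pairs of
  consecutive edges to be \emph{bumps}, and let $\bcount(\pi)$ be the
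  number of bumps of a walk $\pi$. Let $M_k$ be the matrix, indexed by
  the vertices, of total weights of the walks with $k$ edges and $k-1$
  bumps. Then the matrix that counts all walks, with the additional
  weight $u^{\bcount(\pi)}z^{|\pi|}$, is the formal series
  $$\Big(1-\sum_{k\ge1}(u-1)^{k-1}z^kM_k\Big)^{-1}.$$
\end{prop}
\begin{proof}
  Write $u^{\bcount(\pi)}$ as the sum of $(u-1)^{|B|}$ over all sets $B$
  of bumps of $\pi$, and cut $\pi$ at every junction not in $B$.
\end{proof}
When the bumps are the pairs $(e,\bar e)$, summing separately over odd
and even $k$ gives the main theorem of~\cite{Bar} for finite graphs.

\begin{proof}[Proof of the second inequality of~\eqref{eq:b}]
  It suffices to show that $1-\alpha/\omega\le C/\ell$ for every integer
  $\ell$ that exceeds a fixed constant and satisfies $1-\nu<c_1/\ell$.
  Choose a finitely supported unit vector $\phi\ge0$ with
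  $\cE(\phi)\le c_1/\ell$. Let $\Phi$ be a fixed Schottky set with $20$
  elements. Let $m(g)$ be the coefficient of $g$ in $(W+W^*)/2$, so
  $m(g)=m(g^{-1})\le\omega^{-\ell}$. By~\eqref{eq:ends}, and since $\ell$
  is large, $\delta(g)>2D+4\kappa$ whenever $m(g)>0$.

  Define a graph on the support of $\phi$. For each straight sequence
  $(a^{-1},g,a')$ with $a,a'\in\Phi$ and $m(g)>0$, put an edge of weight
  $m(g)/400$ from $y$ to $ya^{-1}ga'$, whenever both points are in the
  support. Two consecutive edges form a bump if the element $a'$ of the
  first equals the element $a$ of the second. Replacing $(a^{-1},g,a')$
  by $(a'^{-1},g^{-1},a)$ reverses the edges, and respects weights and
  bumps. So $M_k$ is symmetric. Its row sums, and hence its norm, are at
  most $20^{1-k}$.

  Put $\psi=\frac1{20}\sum_{a\in\Phi}a\phi$; for large $\ell$ we have
  $\|\psi-\phi\|\le1/40$. The triples that are not straight have total
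  weight at most $2/20$. Therefore
  $$\scal{M_1\phi}\phi\ge\scal{W\psi}\psi-\frac1{10}\ge\frac9{10}-\frac1{20}-\frac1{10}=\frac34.$$
  The matrix $X(z)=1+\sum_{k\ge1}(-z)^kM_k$ is holomorphic for $|z|<20$
  and symmetric for real $z$. We have $X(0)=1$ and
  $$\scal{X(2)\phi}\phi\le1-\frac32+\sum_{k\ge2}2^k20^{1-k}=-\frac12+\frac29<0.$$
  So $X(z)$ is singular for some $z\in(0,2)$, and the power series
  $X(z)^{-1}$ has radius of convergence less than $2$.

  Apply Proposition~\ref{prop:bump} with $u=0$. There are vertices
  $y,y'$ and infinitely many $k$ such that the walks from $y$ to $y'$
  with $k$ edges and no bump have total weight at least $2^{-k}$. There
  are then at least $(\omega^\ell/2)^k$ such walks. Each spells a
  straight sequence of $3k$ terms, whose product $x$ satisfies $yx=y'$
  and $|x|\le k(\ell+C)$. Removing the terms one at a time and using
  Lemma~\ref{lem:W}(2), we see that each $x$ comes from at most $C^k$
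  walks. The set of $x$ with $yx=y'$ is a two-sided translate of $\Xi$.
  Hence
  $$\max\{\alpha,1\}^{\ell+C}\ge\omega^\ell/C,$$
  which for large $\ell$ gives $1-\alpha/\omega\le C/\ell$.
\end{proof}

\subsection{The Coefficients}\label{subs:coeff}
Now $\Xi$ is normal, $\Gamma=\Pi/\Xi$, and constants may depend on
$\Xi$. Put $b_n=\omega^{-n}|\Xi\cap B_n|$; by Lemma~\ref{lem:sphere}
this is comparable to the middle term of~\eqref{eq:c}. The functional
$\tau(X)=\scal{X\one}\one$ is the trace of the von Neumann algebra of
$\Gamma$. The sequence $p_{2n}$ is non-increasing, and
$d^{-n}\le p_{2n}\le\nu^{2n}$.

\begin{proof}[Proof of the lower bound in~\eqref{eq:c}]
  If $\Xi$ is finite then $\nu<1$, and
  $p_{2Nn}\le\omega^{-n}\le b_n$ for large $N$. Suppose $\Xi$ is
  infinite, and take a Schottky set $\Phi\subset\Xi$ with three elements.

  Let $e_r$ be the spectral projection of $1-P$ for the interval
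  $[0,r]$, and put $\sigma(r)=\tau(e_r)$. Take $r=c_1/\ell$ and
  $\phi=e_r\one$. By Lemma~\ref{lem:W}, $\|W\phi\|^2\ge\|\phi\|^2/2$. The
  trace property and Jensen's inequality give
  $$\tau\big((W^*W)^k\big)\ge\tau\big(e_r(W^*W)^ke_r\big)=\scal{(W^*W)^k\phi}\phi\ge2^{-k}\sigma(c_1/\ell).$$
  So at least $2^{-k}\omega^{2k\ell}\sigma(c_1/\ell)$ sequences of $2k$
  elements of $A_\ell\cup A_\ell^{-1}$ have their product in $\Xi$. If
  $\ell$ exceeds some constant $\ell_0$, we can make each of them straight
  by inserting an element of $\Phi$ between consecutive terms. The
  product remains in $\Xi$, because $\Xi$ is normal. Its length is at
  most $2k(\ell+C_2)$ for some integer $C_2$, and by
  Lemma~\ref{lem:W}(2) each product arises at most $C^k$ times.

  Given $n,k\ge1$, take $\ell=\lfloor n/2k\rfloor-C_2$. If $\ell>\ell_0$
  we obtain
  $$\sigma(c_1k/n)\le C^kb_n.$$
  Otherwise $n\le Ck$, and the same inequality follows from
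  $b_n\ge\omega^{-n}$. For a large integer $N$, then,
  $$\tau\big(e^{-Nn(1-P)}\big)\le\sum_{k\ge1}e^{-Nc_1(k-1)}C^kb_n\le2Cb_n.$$
  The left side is the average of $p_j$ for a Poisson variable $j$ of
  mean $Nn$. With probability bounded below, $j$ is even and at most
  $2Nn$. So the left side is at least $cp_{2Nn}$.
\end{proof}

\begin{lem}\label{lem:equal}
  For some $\ell$, the elements $v^{-1}w$ with $v,w\in\cC^*$ and
  $|v|=|w|=\ell$ generate a subgroup $H(\ell)$ of finite index in $\Pi$.
\end{lem}
\begin{proof}
  Let $\ell$ range over the lengths of non-empty words of $\cC^*$. For
  such a word $w$, both $H(\ell)$ and $w^{-1}H(\ell)w$ lie in
  $H(\ell+|w|)$. So the $H(\ell)$ have a directed union $H'$, and
  $H''=\bigcup_{k\ge0}w^kH'w^{-k}$ is an increasing union. The group
  $wH'w^{-1}$ depends only on $|w|$, and any two words have powers of
  equal length. Hence $H''$ does not depend on $w$, and is normal in
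  $H$.

  Words of $\cC^*$ of equal length have equal images in $H/H''$. This
  finitely generated group is therefore abelian, and any homomorphism
  from it to $\R$ is proportional to the length on $\cC$. By
  Theorem~\ref{thm:renewal}(3) such a homomorphism vanishes. So $H''$
  has finite index. It is then finitely generated, and thus equals
  $w^kH(\ell)w^{-k}$ for some $k$ and $\ell$.
\end{proof}

\begin{proof}[Proof of the upper bound in~\eqref{eq:c}]
  Take $\ell$ from Lemma~\ref{lem:equal}, and let $X$ be the uniform
  measure on the words of $\cC^*$ of length $\ell$. Then $X^*X$ is a
  symmetric finitely supported probability measure, whose support
  generates a subgroup of finite index in $\Gamma$. By the theorem of
  Pittet and Saloff-Coste~\cite{PSC}, the return probabilities at even
  times of any two such measures agree up to a constant factor and a
  linear change of time. Thus
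  $$\tau\big((X^*X)^{2k}\big)\le Cp_{2\lfloor ck\rfloor}.$$
  H\"older's inequality for traces~\cite{FK}, together with
  $\|X\|\le1$, gives for $r\ge4k$ and any group elements $h_i$
  \begin{equation}\label{eq:holder}
    \tau(h_0Xh_1\cdots Xh_r)\le\tau\big((X^*X)^{2k}\big).
  \end{equation}

  Gather the random words $\gamma_1,\gamma_2,\dots$ into batches, closing
  each batch as soon as its length is at least $\ell$. The batches are
  independent and identically distributed, and their lengths have
  exponential tails. A batch has length exactly $\ell$ with positive
  probability, and its conditional law is then $X$. We can therefore
  choose $m$ and $k$ proportional to $n$ so that, outside an event of
  probability at most $Ce^{-cn}$, the first $m$ batches have total length
  at most $n$ and at least $4k$ of them have length $\ell$.

  Condition on which of the first $m$ batches have length $\ell$, and on
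  the values of all other batches. Outside the exceptional event, this
  determines whether $n$ is a renewal time, and $x_n$ then has a law of
  the form $h_0Xh_1\cdots Xh_r$ with $r\ge4k$. By~\eqref{eq:holder}, for
  every coset $y\in\Gamma$,
  $$\omega^{-n}\,\#\{w\in\cC^*\cap y:\ |w|=n\}\le Cp_{2\lfloor cn\rfloor}+Ce^{-cn}.$$

  Insert this bound in the decomposition of Theorem~\ref{thm:renewal}.
  By thinness, the words of $\cL_0$, and those whose factors in $\cI_j$
  and $\cT_j$ have total length above $n/2$, contribute at most
  $Ce^{-cn}$. So $\omega^{-n}f_n$ satisfies a bound of the same form, and
  hence so does $b_n=\sum_{i\le n}\omega^{i-n}\cdot\omega^{-i}f_i$.
  Finally, since $p_{2j}\ge d^{-j}$, the term $e^{-cn}$ is absorbed on
  decreasing the constant in $p_{2\lfloor cn\rfloor}$.
\end{proof}

\section{Examples}\label{sec:ex}
We show here that three natural strengthenings of
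Theorem~\ref{thm:main} are false.

\subsection{Free Products}
The ratio of $1-\alpha/\omega$ to $1-\nu$ need not have a limit as
$\nu\to1$. So in general no formula, differentiable at $\nu=1$,
expresses $\alpha$ in terms of $\nu$.

Take $\Pi=(\Z/2\Z)^{*3}*(\Z/3\Z)^{*2}$, generated by the $d=7$
non-trivial elements of the factors. Let $q_i$ be the order of the $i$th
factor, and $A_i$ the sum of its non-trivial elements. Calling two
consecutive letters from the same factor a bump, the computation of
Proposition~\ref{prop:bump} gives
$$Z(t)^{-1}=1-\sum_i\frac{tA_i}{1+tA_i}=\psi(t)+\sum_i\theta_{q_i}(t)\,(q_i-1-A_i),$$
where
$$\psi(t)=\frac{1-4t-8t^2}{(1+t)(1+2t)},\qquad\theta_q(t)=\frac t{(1-t)(1+(q-1)t)}.$$
Let $q\in\{2,3\}$, and let $\Xi$ be the preimage of a subgroup under the
retraction onto the free product $\Pi_q$ of the factors of order $q$. On
$\ell^2(Y)$ the right side becomes $\psi(t)+7\theta_q(t)(1-P)$. For $\nu$
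close to $1$, the first positive singularity $1/\alpha$ of $F$ is thus the
root of $\psi(t)+7\theta_q(t)(1-\nu)$ near $1/\omega$, and
$$\frac{1-\alpha/\omega}{1-\nu}\longrightarrow\frac{7\omega\,\theta_q(1/\omega)}{|\psi'(1/\omega)|}\qquad\text{as }\nu\to1.$$
The two values of $q$ give different limits.

In both families there are subgroups with $\nu<1$ arbitrarily close to
$1$. Indeed $\Pi_q$ maps onto a plane crystallographic group. Exhaust the
kernel by finitely generated subgroups. These are quasiconvex and of
infinite index, so they have $\nu<1$~\cite{Kap}. Their spectral radii tend
to $1$, because $\nu=\sup_np_{2n}^{1/2n}$ and the quotient is amenable.

\subsection{Other Groups}
Neither half of~\eqref{eq:b} holds for all groups of exponential growth.
In $\mathbb F_2\times\mathbb F_2$ with its standard generators, the first
factor has $\alpha=\omega=3$ and $\nu<1$. In an amenable group of
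exponential growth, the trivial subgroup has $\nu=1$ and $\alpha=0$.

\subsection{Graphs of Large Girth}
The integer $N$ in~\eqref{eq:c} has to depend on $\Xi$, even when $\Pi$ is
free. Lubotzky, Phillips and Sarnak~\cite{LPS} construct, for infinitely
many primes $q$, a quotient of $\mathbb F_3$ of order less than $q^3$ whose
Cayley graph has girth at least $4\log_5q-\log_54$. For $n$ just below the
girth, the middle term of~\eqref{eq:c} is $O(q^{-4})$, whereas
$p_{2m}\ge q^{-3}$ for every $m$.

\section{Further Work}
Our proof of~\eqref{eq:c} uses the trace, and therefore the normality of
$\Xi$.
\begin{problem}
  For which non-normal subgroups does~\eqref{eq:c} hold?
\end{problem}

Grigorchuk's formula also says that $\nu$ takes its smallest possible value
exactly when $\alpha\le\sqrt\omega$. The inequalities~\eqref{eq:b} give no
information of this kind.
\begin{problem}
  For which $(\Pi,S)$ is this description of the subgroups of minimal
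  spectral radius valid?
\end{problem}

\end{document}
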